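\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\QZ}{\Q/\Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\Ket}{K^{\mathrm{et}}}
\newcommand{\tors}{\mathrm{tors}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Odd $K$-groups of cyclic group rings]{The odd $K$-groups of the integral group ring of a cyclic group}
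\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the groups $K_{2i-1}(\Z[G])$ for every finite cyclic group $G$. They inject into the $K$-groups of the maximal order, and their torsion is described by homogeneous polynomial functions on the character group. The main step is a filtration of the free loop space of $BC_{p^n}$ by characters of the circle taken in arithmetic progression.
\end{abstract}

\maketitle

\section{Introduction}

To find the slices of $S^{\infty\lambda}\wedge H\underline{\Z}$, Hill, Hopkins and Ravenel \cite{HHR} trade the copies of $\lambda$, one at a time, for the characters $\lambda(1),\lambda(3),\lambda(5),\dots$. The trade is invisible on underlying spectra. Its effect is to make all the fixed point sets grow at a predictable rate, and this reduces the problem to calculations with representation spheres. We build an infinite lens space from a similar sequence of characters, and use it to compute algebraic $K$-groups of group rings.

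Let $G$ be cyclic of order $N$, and let
\[
\cM=\prod_{d\mid N}\Z[\zeta_d]
\]
be the maximal order in $\Q[G]$. The classical description of $K_1(\Z[G])$ has two parts:
\begin{enumerate}
\item it injects into $K_1(\cM)$, by Bass, Milnor and Serre \cite{BMS}, and
\item its torsion subgroup is $\pm G$, by Higman \cite{Hig}.
\end{enumerate}
We extend both to all odd degrees.

\begin{theorem}\label{thm:A}
For every finite cyclic group $G$ and every $i\geq1$, the map $K_{2i-1}(\Z[G])\to K_{2i-1}(\cM)$ is injective and the map $K_{2i}(\Z[G])\to K_{2i}(\cM)$ is surjective.
\end{theorem}

The torsion is measured by the $e$-invariant. This is Suslin's isomorphism
\[
e\colon K_{2i-1}(\C)_{\tors}\cong K_{2i}(\C;\QZ)\cong\pi_{2i}(ku;\QZ)=\QZ .
\]
Identify the character group $\widehat G$ with $\Z/N$. Each character is a ring map $\chi\colon\cM\to\C$, so a torsion class $x\in K_{2i-1}(\cM)$ gives a function
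\[
\phi_x\colon\Z/N\to\QZ,\qquad \phi_x(\chi)=e(\chi_*x).
\]

\begin{definition}
A function $\phi\colon\Z/N\to\QZ$ is \emph{homogeneous} of weight $i$ if $\phi(as)=a^i\phi(s)$ for all $a\in\widehat\Z^\times$. It has \emph{degree at most $i$} if $\Delta^{i+1}\phi=0$, where $\Delta\phi(s)=\phi(s+1)-\phi(s)$. Let $\cP_i(N)$ be the group of functions with both properties.
\end{definition}

Each $\phi_x$ is homogeneous of weight $i$, because $\mathrm{Aut}(\C)$ acts on $K_{2i-1}(\C)_{\tors}$ by the $i$th power of the cyclotomic character.

\begin{theorem}\label{thm:B}
Let $i\geq2$. A torsion class $x\in K_{2i-1}(\cM)$ comes from $K_{2i-1}(\Z[G])$ if and only if $\phi_x$ has degree at most $i$.
\end{theorem}

Since the ranks are known, this determines the odd $K$-groups completely (Corollary~\ref{cor:groups}). In particular their torsion is $\cP_i(N)$, up to an explicit correction at the prime $2$. Note that $\cP_1(N)=\pm G$. We do not determine the even $K$-groups.

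Kuku \cite{Ku1,Ku2} proved that the groups $K_j(\Z[G])$ are finitely generated and found their ranks, and Kolster and Laubenbacher \cite{KL} studied the kernels of the maps to the local $K$-groups. When $N$ is prime, Theorem~\ref{thm:A} follows from the work of Land and Tamme on the Rim square \cite{LT} and the calculation of $K_*(\THH(\F_p))$ by Bay\i nd\i r and Moulinos \cite{BM}. The assembly map for the topological cyclic homology of group algebras is studied in \cite{LRRV}, and bounds on the exponents of the Nil groups were recently given in \cite{CMPT}. We know of no earlier determination of the higher odd $K$-groups for general $N$.

Our argument has two main sources. The spheres in \S\ref{sec:cast} are those found by Hesselholt and Madsen for truncated polynomial algebras \cite{HM2}, and we depend on the calculation made with them by Angeltveit, Gerhardt and Hesselholt \cite{AGH}. The use of symbols in \S\ref{sec:even} is modeled on the calculations of $SK_1$ in \cite{ADOS}.

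One convention is in force from here to the end of \S\ref{sec:local}. We fix a prime $p$, which may be $2$. Spectra are \emph{completed at $p$} unless we say otherwise, and $\QZ$ means $\Q_p/\Z_p$. We take $N=p^n$, write $P=\mu_N$ for the group, and put $\Lambda=W[P]$, where $W$ is the ring of integers in a finite unramified extension of $\Q_p$. We fix an embedding $\overline{\Q}_p\subset\C$.

\subsection{Representations and even spaces}
Let $\T$ be the circle group and $\lambda(m)$ its character $\tau\mapsto\tau^m$. If $Y$ is a $\T$-space, then so is $Y^{C_p}$, through the isomorphism $\T\cong\T/C_p$. Unbased spaces are given a disjoint base point without comment.

A based $\T$-space is \emph{even} if it is built from the base point by a sequence of cofibrations whose quotients are spheres $S^V$ of complex representations. If $Y$ is even, then so is $Y^{C_p}$.

\subsection{Topological cyclic homology}
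Everything in this subsection and the next is known. General references for this one are \cite{BHM,HM1,Mad}. Put
\[
T^k(Y)=\big(\THH(W)\wedge Y\big)^{C_{p^k}},\qquad E^k_*(Y)=\pi_*\big(T^k(Y);\QZ\big),
\]
with $T^{-1}(Y)$ contractible. The groups $E^k_*$ commute with sequential colimits. There is a natural cofiber sequence
\begin{equation}\label{eq:norm}
\big(\THH(W)\wedge Y\big)_{hC_{p^k}}\to T^k(Y)\xrightarrow{R}T^{k-1}(Y^{C_p}).
\end{equation}
The inclusion of fixed points $F\colon T^{k+1}(Y)\to T^k(Y)$ restricts to the transfer on homotopy orbits. When $Y$ comes with an equivalence $\psi\colon Y\to Y^{C_p}$, we set
\[
\TC(Y)=\operatorname*{holim}_k\ \operatorname{fib}\big(R-F\colon T^{k+1}(Y)\to T^k(Y)\big).
\]

The free loop space $\cL=\mathrm{Map}(\T,BP)$ has $\psi(\gamma)(\tau)=\gamma(\tau^p)$, and $\TC(\cL)\simeq\TC(\Lambda)$. The inclusion of the constant loops induces the assembly map
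\[
\alpha\colon\TC(BP)\simeq\TC(W)\wedge BP_+\to\TC(\Lambda),
\]
which the cyclotomic trace matches with the assembly map in $K$-theory. The trace identifies $K(W)$ and $K(\Lambda)$ with the connective covers of $\TC(W)$ and $\TC(\Lambda)$. The cofiber of $K(W)\to\TC(W)$ is $\Sigma^{-1}H\Z_p$.

We need two calculations. The first is \cite[Theorem B]{AGH}, and the second is due to B\"okstedt and Madsen \cite{BoM} and, for $p=2$, to Rognes \cite{Ro}.

\begin{theorem}\label{thm:quoted}
Let $W=\Z_p$.
\begin{enumerate}
\item For every complex representation $V$, the group $\pi_jT^k(S^V)$ is finite for odd $j$, and finitely generated free over $\Z_p$ for even $j$.
\item The Frobenius $\THH(W)\to\THH(W)^{tC_p}$ is a connective cover.
\end{enumerate}
\end{theorem}

\subsection{The $K$-theory of local fields}\label{sec:fields}
The references here are \cite[Chapter VI]{Wei} and \cite{Th,RO}. Let $L$ be a finite extension of $\Q_p$ with ring of integers $\cO$, and let $\Ket(L)=L_{K(1)}K(L)$. For a finite complex $Y$ and $A=\Z_p$, $\Z/p$ or $\QZ$, there is a descent spectral sequence
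\begin{equation}\label{eq:descent}
H^s\big(L;KU_t(Y;A)\big)\Longrightarrow\pi_{t-s}\big(\Ket(L)\wedge Y;A\big).
\end{equation}
It is concentrated in $s\leq2$ and is compatible with products. The Galois group acts by Adams operations through the cyclotomic character, and the edge map is induced by $K(\C)\to ku$.

The map $K(\cO)\to\Ket(L)$ is an isomorphism on $\pi_j$ for $j\geq2$. On $\pi_0$ and $\pi_1$ it is injective with cokernel $\Z_p$. The group $\pi_{-1}\Ket(L)=H^1(L;\Z_p)$ is torsion free. For $i\geq1$ the group $K_{2i}(\cO)=H^2(L;\Z_p(i+1))$ is finite, and the $e$-invariant gives
\begin{equation}\label{eq:localtors}
K_{2i-1}(\cO)_{\tors}\cong K_{2i}(\cO;\QZ)\cong H^0\big(L;\QZ(i)\big)\subset\QZ .
\end{equation}

\section{The cast: some spaces of polynomials}\label{sec:cast}

Every component of $\cL$ is an infinite lens space. We will build these lens spaces from characters in arithmetic progression.

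\subsection{Forms of $BP$}

\begin{definition}
For $g\in\Z/N$, let $\cU_g\subset\C[z]$ be the span of the monomials $z^m$ with $m\geq1$ and $m\equiv g\bmod N$. Let $P$ act on it by scalars, and put
\[
X_g=S(\cU_g)/P,\qquad X=\coprod_{g}X_g .
\]
The circle acts on $X$ by $(\tau f)(z)=f(\tau^{1/N}z)$. Let $X(m)\subset X$ consist of the polynomials of degree at most $m$.
\end{definition}

A different choice of $N$th root multiplies $f$ by an element of $P$, so the action is well defined. As a representation of the $N$-fold cover of $\T$, we have $\cU_g=\bigoplus_{m\equiv g}\lambda(m)$. For $N=2$ and $g=1$ this is the sequence of \cite{HHR}. Constant polynomials have been left out on purpose: we will use that $X(0)$ is empty.

\begin{proposition}\label{prop:self}
The map $\psi(f)(z)=f(z^p)$ is a $\T$-homeomorphism $X\to X^{C_p}$. It identifies $X(\lfloor m/p\rfloor)$ with $X(m)^{C_p}$, and $\coprod_{ph=g}X_h$ with $X_g^{C_p}$.
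\end{proposition}

\begin{proof}
The class of $f$ is fixed by $C_p$ exactly when $e^{2\pi i m/pN}$ is one and the same element of $P$ for all exponents $m$ occurring in $f$. This says that the exponents are divisible by $p$ and congruent modulo $pN$. Equivariance is the formula $\tau\psi(f)=\psi(\tau^pf)$.
\end{proof}

\begin{proposition}\label{prop:model}
There is a $\T$-map $X\to\cL$ which commutes with $\psi$ up to $\T$-homotopy and is an equivalence on the fixed points of every $C_{p^k}$.
\end{proposition}

\begin{proof}
Let $c\colon X\to BP$ classify the cover $\coprod S(\cU_g)\to X$, and send $f$ to the loop $\tau\mapsto c(\tau f)$. The orbit of a point of $X_g$ lifts to a path from $f$ to $e^{2\pi ig/N}f$. Hence the components $X_g$ go to distinct components of $\cL$, and each does so by an equivalence.

The map $\psi$ pulls the cover back to itself, so $c\psi\simeq c$. This gives the required $\T$-homotopy. Since $\psi^k$ is a homeomorphism onto the $C_{p^k}$-fixed points of both spaces, the last claim follows.
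\end{proof}

We may therefore identify $E^k_*(\cL)$ with $E^k_*(X)$, compatibly with $R$ and $F$.

\subsection{Forms of $\CP^\infty$}
Let $\PP_g$ be the projective space of $\cU_g$, let $\PP=\coprod\PP_g$, and filter $\PP$ by degree as before. Then $X$ is the circle bundle of the $\T$-equivariant line bundle $\xi=\cO(-1)^{\otimes N}$ over $\PP$. Writing $\Th(m)$ for the Thom space of $\xi$ over $\PP(m)$, we get cofiber sequences
\begin{equation}\label{eq:gysin}
X(m)_+\to\PP(m)_+\to\Th(m),\qquad 0\leq m\leq\infty .
\end{equation}

\begin{proposition}\label{prop:even}
The spaces $\PP(m)_+$ and $\Th(m)$ are even, as are their summands indexed by $g$.
\end{proposition}

\begin{proof}
The complement of $\PP(m-1)$ in $\PP(m)$ consists of the monic polynomials $z^m+c_1z^{m-N}+\dots+c_dz^{m-dN}$, where $d=\lfloor(m-1)/N\rfloor$. This is the representation $V=\lambda(-1)\oplus\dots\oplus\lambda(-d)$, and over it $\xi$ is the product bundle with fiber $\lambda(m)$. The filtration quotients are thus $S^V$ and $S^{V\oplus\lambda(m)}$.
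\end{proof}

\section{The homotopy of $\THH(W)$ on even spaces}

With coefficients in $\QZ$, even spaces have their homotopy in even degrees. We also need to know how $F$ acts.

\begin{theorem}\label{thm:even}
If $Y$ is even, then $E^k_{2i-1}(Y)=0$ and $F\colon E^{k+1}_{2i}(Y)\to E^k_{2i}(Y)$ is onto, for all $i$ and $k$.
\end{theorem}

\begin{proof}
The two assertions together pass to extensions and colimits, so we may take $Y=S^V$.

We may also take $W=\Z_p$. Indeed, $W$ is a factor of $\Z_p[C_m]$ for some $m$ prime to $p$. The map from the free loop space of $BC_m$ to its set of components is a $p$-adic equivalence on the fixed points of each $C_{p^j}$. So as a $C_{p^{k+1}}$-spectrum, $\THH(W)$ is a retract of a sum of $m$ copies of $\THH(\Z_p)$.

Put $Z=T^k(S^V)$. Theorem~\ref{thm:quoted}(1) gives the vanishing, and an exact sequence
\[
0\to\pi_{2i}Z\otimes\QZ\to E^k_{2i}(S^V)\to\pi_{2i-1}Z\to0 .
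\]
The composite of the transfer with $F$ is multiplication by $p$, so the divisible group on the left is in the image of $F$. It remains to lift a class in $\pi_{2i-1}Z$ to $T^{k+1}(S^V)$.

The circle $\T/C_{p^k}$ acts on $Z$. Its homotopy fixed points are the limit of a tower whose layers are even desuspensions of $Z$. Each stage has finite odd homotopy groups, while the obstructions to lifting an odd class to the next stage lie in torsion free groups. So our class lifts to the homotopy fixed points of the circle, and hence to $Z^{hC_p}$.

Let $2c=\dim_{\mathbb R} V^{C_{p^{k+1}}}$. The cofiber of $T^{k+1}(S^V)\to Z^{hC_p}$ is also the cofiber of
\[
\Phi^{C_p}Z=\Sigma^{2c}\THH(W)\to Z^{tC_p}.
\]
Iterating \eqref{eq:norm} and applying the Tate orbit lemma \cite[I.2.1]{NS}, we find
\[
Z^{tC_p}\simeq\big(\THH(W)\wedge S^{V^{C_{p^k}}}\big)^{tC_p}\simeq\Sigma^{2c}\THH(W)^{tC_p},
\]
and the map above becomes the suspended Frobenius. By Theorem~\ref{thm:quoted}(2), its cofiber has homotopy only in degrees below $2c$. Our class therefore lifts if $2i-1\geq2c$. Otherwise it is zero, since $Z$ is $2c$-connective.
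\end{proof}

Applying the vanishing to $Y^{C_p}$ in \eqref{eq:norm}, and to the spaces in \eqref{eq:gysin}, gives two exact sequences.

\begin{corollary}\label{cor:exact}
For even $Y$, the sequence
\begin{equation}\label{eq:left}
0\to\pi_{2i}\big((\THH(W)\wedge Y)_{hC_{p^k}};\QZ\big)\to E^k_{2i}(Y)\xrightarrow{R}E^{k-1}_{2i}(Y^{C_p})
\end{equation}
is exact. For $0\leq m\leq\infty$, so is
\begin{equation}\label{eq:four}
0\to E^k_{2i}(X(m))\to E^k_{2i}(\PP(m))\to E^k_{2i}(\Th(m))\to E^k_{2i-1}(X(m))\to0 .
\end{equation}
\end{corollary}

The same reasoning applies to a circle bundle with trivial action. In particular, a faithful character of $P$ induces an injection
\begin{equation}\label{eq:BP}
E^k_{2i}(BP)\hookrightarrow E^k_{2i}(\CP^\infty).
\end{equation}

\begin{lemma}\label{lem:bounded}
Let $Y$ be even with homology of finite type, and fix $a\geq1$. Suppose that classes $x^k\in E^k_{2i}(Y)$, for $k\geq0$, satisfy
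\[
Fx^{k+1}=x^k,\qquad Rx^k=0,\qquad p^ax^k=0 .
\]
Then they are all zero.
\end{lemma}

\begin{proof}
Let $Z$ be the uncompleted smash product of $\THH(W)\wedge Y$ with the Moore spectrum of $\QZ$. Its homotopy is in even degrees by Theorem~\ref{thm:even}, so the same is true of $Z_{h\T}$.

By \eqref{eq:left}, the $x^k$ are classes in $\pi_{2i}Z_{hC_{p^k}}$, compatible under the transfers. Each is the Bockstein of a class in the finite group $\pi_{2i+1}(Z_{hC_{p^k}};\Z/p^a)$, and by finiteness these classes can be chosen compatibly. The circle transfer $\Sigma Z_{h\T}\to\operatorname{holim}_kZ_{hC_{p^k}}$ is a $p$-adic equivalence \cite[\S4.4]{Mad}. So the chosen classes come from $\pi_{2i+1}(\Sigma Z_{h\T};\Z/p^a)$, and the $x^k$ come from $\pi_{2i}\Sigma Z_{h\T}=0$.
\end{proof}

\section{The assembly map}

We will see that all odd torsion in $\TC(\Lambda)$ comes from constant loops. The filtration by degree enters in \S\ref{sec:strip}, and the conclusion is drawn in \S\ref{sec:cofiber}.

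\subsection{Removing one character at a time}\label{sec:strip}

\begin{theorem}\label{thm:onto}
The map $R-F\colon E^{k+1}_{2i-1}(\cL)\to E^k_{2i-1}(\cL)$ is onto for all $i$ and $k$.
\end{theorem}

\begin{proof}
We show by induction on $m$ that every class coming from $E^k_{2i-1}(X(m))$ is in the image. There is nothing to prove for $m=0$.

Let $m\geq1$ and $y\in E^k_{2i-1}(X(m))$. By Theorem~\ref{thm:even} for $\Th(m)$ and by \eqref{eq:four}, there is an $x\in E^{k+1}_{2i-1}(X(m))$ with $Fx=-y$. Then $y=(R-F)x-Rx$. By Proposition~\ref{prop:self}, the class $Rx$ comes from $X(\lfloor m/p\rfloor)$, and the inductive hypothesis applies to it.
\end{proof}

We want the same statement modulo the constant loops.

\begin{lemma}\label{lem:const}
The map $E^k_{2i}(BP)\to E^k_{2i}(\cL)$ is injective.
\end{lemma}

\begin{proof}
The constant loops map by an equivalence to one component of $\cL^{C_{p^k}}$. In our model that component is $\psi^k(X_0)$. Let $\PP'\subset\PP_0$ be its image, a copy of $\CP^\infty$ on which $C_{p^k}$ acts trivially. By \eqref{eq:BP}, it suffices to show that $E^k_{2i}(\PP')\to E^k_{2i}(\PP_0)$ is injective.

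For $j\leq k$, the inclusion $\PP'\to\PP_0^{C_{p^j}}$ is an underlying equivalence onto a $\T$-invariant component. It is therefore split injective on the homotopy orbit terms of \eqref{eq:left}. Downward induction on $j$ in that sequence shows that $E^{k-j}_{2i}(\PP')\to E^{k-j}_{2i}(\PP_0^{C_{p^j}})$ is injective.
\end{proof}

Let $Y$ be $\cL$ or $\cL/BP$. A class $\hat x\in\pi_{2i}(\TC(Y);\QZ)$ has images $x^k\in E^k_{2i}(Y)$, which satisfy $Rx^k=Fx^k=x^{k-1}$. All of them are killed by a single power of $p$, since $\hat x$ is.

\begin{corollary}\label{cor:detect}
If all the $x^k$ vanish, then so does the Bockstein of $\hat x$ in $\pi_{2i-1}\TC(Y)$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:const}, $E^k_*(\cL)\to E^k_*(\cL/BP)$ is onto in odd degrees. So $R-F$ is onto in odd degrees for both choices of $Y$. It follows that $\hat x$, and with it the Bockstein, maps to zero in each $\operatorname{fib}(R-F)$. The homotopy groups of these fibers are finitely generated over $\Z_p$, so $\pi_*\TC(Y)$ is their inverse limit.
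\end{proof}

\subsection{The cofiber of assembly}\label{sec:cofiber}

\begin{theorem}\label{thm:cofiber}
The odd homotopy groups of $\TC(\cL/BP)$ are torsion free.
\end{theorem}

\begin{proof}
A torsion class of degree $2i-1$ is the Bockstein of some $\hat x$, and we must show that the $x^k$ vanish. Write $\cL/BP=\bigvee_gY_g$ according to the components of $\cL$, and $x^k=\sum_gx^k_g$. Then
\[
Fx^k_g=x^{k-1}_g\qquad\text{and}\qquad Rx^k_g=\sum_{ph=g}x^{k-1}_h .
\]

Suppose that $g\neq0$, so that $Y_g$ is modeled by $X_g$. Any $h$ with $ph=g$ has larger order than $g$. By downward induction on the order, we may assume that $Rx^k_g=0$ for all $k$. Lemma~\ref{lem:bounded} then shows that the images of the $x^k_g$ in $E^k_{2i}(\PP_g)$ are zero. By \eqref{eq:four}, so are the $x^k_g$.

This leaves $g=0$. The underlying space of $Y_0$ is contractible, so $R$ is injective on $E^k_*(Y_0)$ by \eqref{eq:norm}. Since now $Rx^k_0=x^{k-1}_0$, induction on $k$ finishes the proof.
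\end{proof}

\begin{corollary}\label{cor:assembly}
For $i\geq1$, every torsion class in $K_{2i-1}(\Lambda)$ is the Bockstein of $\alpha(\hat y)$ for some $\hat y\in\pi_{2i}(K(W)\wedge BP_+;\QZ)$.
\end{corollary}

\begin{proof}
By the theorem, such a class $x$ lifts to $\pi_{2i-1}(\TC(W)\wedge BP_+)$. It lifts further to a class $y\in\pi_{2i-1}(K(W)\wedge BP_+)$, because $H_{2i}(BP;\Z_p)=0$. This last homotopy group is the sum of $K_{2i-1}(W)$ and a finite group, and the first component of $y$ is the augmentation of $x$. So $y$ is torsion, and is the Bockstein of some $\hat y$.
\end{proof}

\section{The $K$-groups of $W[C_{p^n}]$}\label{sec:local}

Let $L=W[1/p]$, and put $L_k=L(\zeta_{p^k})$ and $\cO_k=W[\zeta_{p^k}]$. The maximal order of $\Lambda[1/p]$ is $\prod_{k=0}^n\cO_k$. Throughout this section $i\geq1$.

\subsection{Polynomial functions}
Let $H$ be the Hopf bundle on $\CP^\infty$. A class $w\in ku_{2i}(\CP^\infty;\QZ)$ gives a function $s\mapsto\langle H^s,w\rangle$ from $\Z$ to $\QZ$. The class dual to $(H-1)^r$ gives $\binom sr$, so we have identified
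\[
ku_{2i}(\CP^\infty;\QZ)=KU_{2i}(\CP^i;\QZ)
\]
with the functions of degree at most $i$. These extend continuously to $\Z_p$. Since $\psi^aH=H^a$, the class $w$ is fixed by all Adams operations exactly when its function is homogeneous of weight $i$.

\begin{lemma}\label{lem:ku}
\begin{enumerate}
\item If $Y$ is a based complex of finite type with only even cells, then $\pi_{2i}(K(W)\wedge Y;\QZ)\to ku_{2i}(Y;\QZ)$ is injective.
\item For $Y=\CP^\infty_+$, the image contains every function of degree at most $i$ that is homogeneous of weight $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a sphere, (1) is \eqref{eq:localtors} together with $K_0(W)=\Z_p$. In general, the skeleta of $Y$ inject in $ku$-homology. A class in the kernel that is carried by a given skeleton thus projects to zero on its top cells, and so is carried by the previous one. Induction gives (1).

For (2), put $Y=\CP^i_+$. A homogeneous function is a Galois invariant class in $KU_{2i}(Y;\QZ)$. It survives in \eqref{eq:descent}, since $s\leq2$ and the odd groups vanish. Let $w\in\pi_{2i}(\Ket(L)\wedge Y;\QZ)$ be a lift, and let $D$ be the cofiber of $K(W)\to\Ket(L)$. We will alter $w$ so that it maps to zero in $D\wedge Y$.

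By \S\ref{sec:fields}, $\pi_jD$ vanishes for $j\geq2$ and is torsion free for $j=\pm1$. Differentials in the Atiyah--Hirzebruch spectral sequence have torsion images, so $\pi_{2i-1}(D\wedge Y)$ is torsion free. The image of $w$ in $D\wedge Y$ therefore comes from the rational group
\[
\pi_{2i}(D\wedge Y)\otimes\Q=H_{2i}(Y;\Q)\otimes\pi_0D .
\]
The kernel $I$ of $\pi_0\Ket(L)\to\pi_0KU$ maps isomorphically to $\pi_0D$. We can thus correct $w$ by a class coming from $H_{2i}(Y;\Q)\otimes I$, and this does not change its image in $KU$.
\end{proof}

\subsection{Odd degrees}
Characters of $P$ are $W$-algebra maps from $\Lambda$ to the rings $\cO_k\subset\C$. By \eqref{eq:localtors}, a torsion class $x$ in $K_{2i-1}(\Lambda)$, or in $\prod_kK_{2i-1}(\cO_k)$, has an associated homogeneous function $\phi_x\colon\Z/N\to\QZ$. In the second case, $\phi_x$ determines $x$.

\begin{theorem}\label{thm:localodd}
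The map $x\mapsto\phi_x$ is an isomorphism from the torsion subgroup of $K_{2i-1}(\Lambda)$ to the $p$-primary part of $\cP_i(N)$.
\end{theorem}

\begin{proof}
Let $\chi\colon BP\to\CP^\infty$ be the faithful character which generates $\widehat P=\Z/N$. Given $\hat y\in\pi_{2i}(K(W)\wedge BP_+;\QZ)$, let $x$ be the Bockstein of $\alpha(\hat y)$. Assembly followed by the character $\chi^s$ and the map $K(\C)\to ku$ is the Kronecker pairing with $\chi^*H^s$. Hence $\phi_x$ is the function given by the image of $\hat y$ in $ku_{2i}(\CP^\infty;\QZ)$. Every torsion class arises this way, by Corollary~\ref{cor:assembly}, so $\phi_x$ always has degree at most $i$.

Suppose that $\phi_x=0$. By Lemma~\ref{lem:ku}(1), $\hat y$ maps to zero in $K(W)\wedge\CP^\infty_+$. By \eqref{eq:BP}, it then maps to zero in every $E^k_{2i}(BP)$. So $\alpha(\hat y)$ maps to zero in every $E^k_{2i}(\cL)$, and $x=0$ by Corollary~\ref{cor:detect}.

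Finally, let $\phi$ be a $p$-primary element of $\cP_i(N)$, viewed as a periodic function on $\Z$. By Lemma~\ref{lem:ku}(2), it comes from a class $w\in\pi_{2i}(K(W)\wedge\CP^\infty_+;\QZ)$. The cofiber of $BP_+\to\CP^\infty_+$ is the Thom space of $H^N$. In $ku$-homology the map to it is the cap product with the Euler class, which sends $\phi$ to $\pm(\phi(s+N)-\phi(s))=0$. By Lemma~\ref{lem:ku}(1) for the Thom space, $w$ lifts to a class $\hat y$ as above, and the resulting $x$ has $\phi_x=\phi$.
\end{proof}

\begin{corollary}\label{cor:localinj}
The map $K_{2i-1}(\Lambda)\to\prod_kK_{2i-1}(\cO_k)$ is injective on torsion.
\end{corollary}

\subsection{Even degrees}\label{sec:even}
Here we can write down enough classes by hand. Let $W'=W[\zeta_p]$ and $\Lambda'=W'[P]$, and let $t$ generate $P$. The ring $\Lambda'[1/p]$ is a product of fields. One is $W'[1/p]$, where $t=1$. The others are the fields $L_{k,c}\cong L_k$, for $1\leq k\leq n$ and $c\in\F_p^\times$, in which $t^{p^{k-1}}=\zeta_p^c$.

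\begin{lemma}\label{lem:symbols}
The map $K_2(\Lambda')\to\prod_{L'}H^2(L';\Z/p(2))$ is onto, where $L'$ runs over these fields.
\end{lemma}

\begin{proof}
The first factor is hit by $K_2(W')$. So it suffices, for each $k\geq1$, to realize arbitrary values on the fields $L_{k,c}$ by a class which vanishes on the first factor and on the fields with smaller $k$.

Take the symbol $\{t,u\}$, where
\[
u=1+(t-1)^{p^{k-1}-1}\sum_{j=1}^{p-1}a_j\,(t^{p^{k-1}}-1)^j(\zeta_p-1)^{p-1-j},\qquad a_j\in W .
\]
We have $u=1$ in all the earlier fields. In $L_{k,c}$, the element $\varpi=(t-1)^{p^{k-1}-1}(\zeta_p-1)^{p-1}$ has valuation $p^k-1$, and
\[
u\equiv1+\Big(\sum_ja_jc^j\Big)\varpi
\]
modulo terms of higher valuation. Any function from $\F_p^\times$ to $W/p$ has the form $c\mapsto\sum a_jc^j$. Hence the classes of $u$ in the quotients $U^{p^k-1}/U^{p^k}$ of the unit filtrations can be prescribed independently for all $c$.

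The extension $L_{k+1}=L_k(t^{1/p})$ has ramification break $p^k-1$. Its norm group therefore contains $U^{p^k}$ and does not contain $U^{p^k-1}$ \cite[V.3]{Se}. So the Hilbert symbol $(t,-)$ maps $U^{p^k-1}/U^{p^k}$ onto $H^2(L_{k,c};\Z/p(2))\cong\mu_p$.
\end{proof}

\begin{theorem}\label{thm:localeven}
The map $K_{2i}(\Lambda)\to\prod_kK_{2i}(\cO_k)$ is onto.
\end{theorem}

\begin{proof}
The target is a finite $p$-group, so it is enough to hit each class $\gamma$ in
\[
\prod_kK_{2i}(\cO_k)/p=\prod_kH^2\big(L_k;\Z/p(i+1)\big)\subset K_{2i}\big(\Lambda[1/p];\Z/p\big).
\]
Choose $b\in K_{2i-2}(W';\Z/p)$ with nonzero image in $H^0(W'[1/p];\Z/p(i-1))$. By the multiplicativity of \eqref{eq:descent}, the product with $b$ carries $H^2(L';\Z/p(2))$ isomorphically to $H^2(L';\Z/p(i+1))$ for each field $L'$ of Lemma~\ref{lem:symbols}. That lemma then gives a class $z'\in K_{2i}(\Lambda';\Z/p)$ whose image over $\Lambda'[1/p]$ is that of $\gamma$.

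The ring $\Lambda'$ is free of rank $p-1$ over $\Lambda$. So the transfer $z\in K_{2i}(\Lambda;\Z/p)$ of $z'$ maps to $(p-1)\gamma=-\gamma$. The Bockstein of $z$ is a torsion class which dies in every $K_{2i-1}(\cO_k)$, and it vanishes by Corollary~\ref{cor:localinj}. Thus $z$ comes from $K_{2i}(\Lambda)$.
\end{proof}

\section{The $K$-groups of $\Z[C_N]$}

We now drop our convention. Spectra are no longer completed, and $G$ is cyclic of any order $N$.

Let $Q$ be the cofiber of $K(\Z[G])\to K(\cM)$ in nonconnective $K$-theory. The groups $K_j(\Z[G])$ are finitely generated, and for $j\geq1$ the map to $K_j(\cM)$ has finite kernel and cokernel (\cite{Ku1,Ku2}; the case $j=1$ is classical). So $\pi_1Q$ is finitely generated and $\pi_jQ$ is finite for $j\geq2$.

The two rings agree once $N$ is inverted, and $K$-theory with supports on $N=0$ depends only on the $N$-adic completion \cite{TT}. Therefore
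\[
Q\simeq\bigvee_{p\mid N}\operatorname{cofib}\big(K(\Z_p[G])\to K(\Z_p\otimes\cM)\big).
\]
Let $P$ be the Sylow $p$-subgroup of $G$. Then $\Z_p[G]$ is a product of rings $\Lambda=W[P]$ as in \S\ref{sec:local}. So $Q$ is the sum, over all $p\mid N$ and all these factors, of the cofibers $Q_\Lambda$ of
\begin{equation}\label{eq:localmap}
K(\Lambda)\to\prod_kK(\cO_k).
\end{equation}

We study \eqref{eq:localmap} after completing at each prime $\ell$. For $\ell=p$ we have \S\ref{sec:local}. For $\ell\neq p$, Gabber rigidity \cite{Ga} shows that $W$, $\Lambda$ and the $\cO_k$ all have the $\ell$-adic $K$-theory of their common residue field, so that \eqref{eq:localmap} is a diagonal map. By Quillen's calculation, the positive even $K$-groups of the residue field vanish, and its odd $K$-groups are detected by the $e$-invariant.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We must show that $\pi_{2i}Q_\Lambda=0$. Its $\ell$-primary part lies in an exact sequence
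\[
K_{2i}(\Lambda;\Z_\ell)\to\prod_kK_{2i}(\cO_k;\Z_\ell)\to\pi_{2i}Q_\Lambda\otimes\Z_\ell\to K_{2i-1}(\Lambda;\Z_\ell)\to\prod_kK_{2i-1}(\cO_k;\Z_\ell).
\]
The first map is onto and the last is injective on torsion. For $\ell=p$ these are Theorem~\ref{thm:localeven} and Corollary~\ref{cor:localinj}, and for $\ell\neq p$ they were just observed. The middle group is finite, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We may assume that $x$ is $\ell$-primary. It comes from $\Z[G]$ exactly when it maps to zero in every finite group $\pi_{2i-1}Q_\Lambda$. This means that its image in $\prod_kK_{2i-1}(\cO_k;\Z_\ell)$ comes from $K_{2i-1}(\Lambda;\Z_\ell)$. Any such preimage is torsion, since $\pi_{2i}Q_\Lambda=0$.

Given an embedding of $W$ in $\C$, the characters of $\Lambda$ form a coset of $\widehat P$ in $\widehat G$, and every coset arises from some factor and some embedding. For $p\neq\ell$, the condition at $p$ is thus that $\phi_x$ be constant on the cosets of $\widehat P$. For $p=\ell$, by Theorem~\ref{thm:localodd}, it is that $\phi_x$ have degree at most $i$ on each coset.

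Altogether, $\phi_x$ must factor through the $\ell$-primary quotient of $\widehat G$ and have degree at most $i$ there. For an $\ell$-primary function this is the same as $\Delta^{i+1}\phi_x=0$, because $\Delta$ is a unit in all factors of $\Z_\ell[\widehat G]$ other than the group ring of that quotient.
\end{proof}

To make the answer explicit, we recall the torsion for rings of integers from \cite[Chapter VI]{Wei}. Let $i\geq2$. If $E$ is a totally imaginary number field, then
\[
e\colon K_{2i-1}(\cO_E)_{\tors}\to H^0\big(E;\QZ(i)\big)
\]
is bijective. For $E=\Q$ it is bijective when $i\equiv0,1\bmod4$, and its source is zero when $i\equiv3\bmod 4$. When $i\equiv2\bmod 4$ it is a surjection of cyclic groups with kernel $\Z/2$.

The sum of the groups $H^0(\Q(\zeta_d);\QZ(i))$ over $d\mid N$ is the group of all homogeneous functions of weight $i$. The factors $\Z$ of $\cM$ correspond to the real characters $s=0$ and, for even $N$, $s=N/2$. Combining our two theorems with Borel's formula for the ranks gives the following.

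\begin{corollary}\label{cor:groups}
For $i\geq2$, the group $K_{2i-1}(\Z[C_N])$ has rank $\lfloor(N-1)/2\rfloor$ if $i$ is even, and $\lfloor N/2\rfloor+1$ if $i$ is odd. Its torsion subgroup is
\begin{enumerate}
\item $\cP_i(N)$, if $i\equiv0,1\bmod4$;
\item the group of $\phi\in\cP_i(N)$ together with a lift of $\phi(s)$ to $K_{2i-1}(\Z)$ at each real character $s$, if $i\equiv2\bmod4$;
\item the group of $\phi\in\cP_i(N)$ that vanish at the real characters, if $i\equiv3\bmod4$.
\end{enumerate}
\end{corollary}

We end by working out the first case. An even function of degree at most $2$ has the form $c_0+c_1s^2$. It lies in $\cP_2(N)$ when $24c_0=0$ and $2Nc_1=N^2c_1=0$. For even $N$, its values at the two real characters differ by $c_1N^2/4$. Pulling back along $K_3(\Z)=\Z/48\to\Z/24$, we get
\[
K_3(\Z[C_N])\cong\Z^{\lfloor(N-1)/2\rfloor}\oplus\Z/48\oplus
\begin{cases}
\Z/N & N\text{ odd},\\
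\Z/4N & N\equiv2\bmod4,\\
\Z/2N\oplus\Z/2 & N\equiv0\bmod4.
\end{cases}
\]

\end{document}
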